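\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ov}{\overline}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}


\begin{document}

\title{Global solution of the focusing Davey-Stewartson II system for arbitrary initial data in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a global solution of the focusing Davey-Stewartson II system for every initial datum $q_0\in L^2(\C)$. At each time the solution has at most $\|q_0\|_2^2/\pi$ singular points, and the mass absorbed by each of them is an integer multiple of $\pi$. The solution has no singularities and scatters if $\|q_0\|_2^2<\pi$, and this constant is sharp. The same holds for an open dense set of data in $L^2(\C)$. On the other hand, every closed subset of a time segment occurs as the set of singular times in that segment, even for entire, rapidly decaying data.
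\end{abstract}

\section{Introduction}

Let $z=x+iy$, $\partial=\frac12(\partial_x-i\partial_y)$, $\dbar=\frac12(\partial_x+i\partial_y)$. We study the Cauchy problem for the focusing Davey-Stewartson II (DSII) system
\begin{equation}\label{ds}
q_t=2iq_{xy}-4q(\ov\varphi-\varphi),\qquad \partial\varphi=\dbar|q|^2,\qquad q(z,0)=q_0(z).
\end{equation}
Denote by $\mathbf B$ the Fourier multiplier $\dbar\partial^{-1}$. A {\it strong solution} on an interval $I\ni0$ is a function $q\in C(I;L^2)\cap L^4_{\rm loc}(I;L^4)$ that satisfies (\ref{ds}) with $\varphi=\mathbf B|q|^2$. Ghidaglia and Saut \cite{gs} proved that for each $q_0\in L^2$ a strong solution exists locally, is unique, and is global if $\|q_0\|_2$ is small. Small smooth data were treated by inverse scattering in \cite{sung}. The lump $q=(1+|z|^2)^{-1}$ is a stationary solution of mass $\|q\|_2^2=\pi$ \cite{app}, and Ozawa \cite{oz} obtained from it a solution of the same mass that blows up.

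For the defocusing system, Nachman, Regev and Tataru \cite{nrt} proved global existence and scattering for all data in $L^2$. In the focusing case, inverse scattering is obstructed by exceptional points of the Dirac operator. The most general large data result known to us is due to Lakshtanov and Vainberg \cite{lv}; see also \cite{lv0}. They assume {\it Condition $Q(R)$}: the function $q_0$ is analytic in $(x,y)$, and $|q_0(x+\gamma_1,y+\gamma_2)|\le Ce^{-R|z|}$ for $\gamma\in\C^2$, $|\gamma|\le R$. For $R$ large, depending on $T$ and on the exceptional points, they continue the solution with data $aq_0$ meromorphically from small $a$ to $a=1$. They show that for $0\le t\le T$ the result is smooth outside a bounded set $S$ whose sections $S_t=S\cap\{t={\rm const}\}$ are real analytic varieties, possibly curves.

We remove the assumptions of analyticity, smoothness and decay, and we prove that each $S_t$ is a finite set, with a sharp bound on its size. We also show that $S$ is empty for generic data of any size. Numerical experiments had suggested that blow-up is generic \cite{kmr}. The solution with singularities is singled out by continuity with respect to $q_0$, and it agrees with the one in \cite{lv} whenever the latter is defined. Finally, we show that finiteness of the sections cannot be improved to finiteness of $S$.

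Let us mention other related work. Perry \cite{perry} introduced the determinant used below, for a smaller class of potentials, and found its first logarithmic derivative. Instability of the exceptional point of the lump was proved in \cite{gk,perry}. Explicit solutions that lose a multiple of $\pi$ of their mass at isolated times were found by Taimanov \cite{tai} and Huang \cite{huang}. For potentials that are smooth on the sphere, a sharp bound on the kernel of the Dirac operator in terms of the mass follows from the Pl\"ucker formula of \cite{flpp}. Our passage to $L^2$ data relies on an estimate from \cite{nrt} and follows the way it is used there.

\section{The solution of the Cauchy problem, main results}

\subsection{The nonlinear Fourier transform}

Integrals are taken over $\C$ with respect to the area $d\sigma$ unless stated otherwise. The convolutions $\dbar^{-1}$ and $\partial^{-1}$ with $\frac1{\pi z}$ and $\frac1{\pi\ov z}$ map $L^{4/3}$ into $L^4$. Let $D=\diag(\dbar,\partial)$ and $Z=\diag(z,\ov z)$. Let $W$ be the space of $\C^2$-valued $f\in L^4$ with $Df\in L^{4/3}$. Then $D:W\to L^{4/3}$ is an isomorphism, and
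\begin{equation}\label{hls}
\|f\|_4\le C_0\|Df\|_{4/3},\qquad f\in W.
\end{equation}
For $v\in L^2$, put
\[
Q_v=\begin{pmatrix}0&-\ov v\\ v&0\end{pmatrix},\qquad \D_v=D-Q_v,\qquad A_v=D^{-1}Q_v,\qquad K_v=\partial^{-1}v\,\dbar^{-1}\ov v .
\]
The operators $\partial^{-1}v$ and $\dbar^{-1}v$ are compact in $L^4$, with norms at most $C\|v\|_2$. Hence $\D_v:W\to L^{4/3}$ is Fredholm of index zero, and it is invertible if and only if $I+K_v$ is invertible in $L^4$. The operators $D$ and $Q_v$ commute with the antilinear map $J\psi=(-\ov{\psi_2},\ov{\psi_1})$. Since $J^2=-I$, the kernel of $\D_v$ has even complex dimension. The transpose of $\D_v$ with respect to $\langle f,g\rangle=\int(f_1g_1+f_2g_2)d\sigma$ is $-\D_{\ov v}$.

For $k\in\C$ and $s\in\R$, let
\[
\theta_{k,s}(z)=e^{-2i\,{\rm Im}(kz+sz^2)},\qquad \theta_k=\theta_{k,0},\qquad \widehat u(k)=\frac1\pi\int\theta_ku\,d\sigma .
\]
The Fourier transform $u\mapsto\widehat u$ is unitary. A point $k$ is {\it exceptional} for $u\in L^2$ if $\ker\D_{\theta_ku}\ne0$, and $\E(u)$ denotes the set of such points. For $k\notin\E(u)$, the {\it nonlinear Fourier transform} is
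\begin{equation}\label{F}
\F u(k)=\widehat u(k)+\frac1\pi\int\ov v\,(\dbar^{-1}v)\,(I+K_v)^{-1}\partial^{-1}v\,d\sigma,\qquad v=\theta_ku .
\end{equation}
Let $\M$ be the Hardy-Littlewood maximal operator. By \cite[Corollary 2.2]{nrt},
\begin{equation}\label{nrt}
\|\dbar^{-1}(\theta_ku)\|_4+\|\partial^{-1}(\theta_ku)\|_4\le C\|u\|_2^{1/2}\big(\M\widehat u(k)\big)^{1/2}.
\end{equation}
Thus, for every $u\in L^2$, the functions on the left are defined by density for almost every $k$, and (\ref{F}) makes sense. Weak convergence of measures will always mean convergence on bounded continuous functions.

\begin{theorem}\label{tP}
For every $u\in L^2$, the set $\E(u)$ is finite. Each $k\in\E(u)$ has a positive integer multiplicity $m(k)$, given by (\ref{mult}) below, and
\begin{equation}\label{planch}
\|\F u\|_2^2+\pi\sum_{k\in\E(u)}m(k)=\|u\|_2^2 .
\end{equation}
Let $\mu[u]=|\F u|^2d\sigma+\pi\sum m(k)\delta_k$. If $u_n\to u$ in $L^2$, then $\F u_n\to\F u$ weakly in $L^2$ and strongly outside any neighborhood of $\E(u)$, and $\mu[u_n]\to\mu[u]$ weakly.
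\end{theorem}

\subsection{Main results}

For $t\neq0$, we use the notation
\begin{equation}\label{ks}
k=\frac z{4t},\qquad s=-\frac1{8t},\qquad \Gamma(z,t)=\frac{e^{ixy/(2t)}}{4|t|}.
\end{equation}
The map $f\mapsto\Gamma(\cdot,t)f(\cdot/4t)$ is unitary in $L^2$, and the group $U(t)$ of the linear equation $q_t=2iq_{xy}$ is given by
\begin{equation}\label{lin}
U(t)q_0(z)=\Gamma(z,t)\,\widehat{\theta_{0,s}q_0}(k).
\end{equation}
We define the solution of (\ref{ds}) by replacing the Fourier transform with $\F$:
\begin{equation}\label{sol}
q(z,t)=\Gamma(z,t)\,\F(\theta_{0,s}q_0)(k),\qquad q(z,0)=q_0(z).
\end{equation}
This formula is suggested by the pseudo-conformal symmetry used in \cite{oz}, which can send any given time to infinity. Let $S$ be the set of points $(z,t)$, $t\ne0$, such that $k\in\E(\theta_{0,s}q_0)$, and let $m(z,t)$ be the corresponding multiplicity. Put
\begin{equation}\label{phi}
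\mu_t=|q(\cdot,t)|^2d\sigma+\pi\sum_{z\in S_t}m(z,t)\delta_z,\qquad \varphi(\cdot,t)=\mathbf B\mu_t .
\end{equation}
Thus $\varphi=\mathbf B|q|^2$ when $S_t=\emptyset$, and each $z_0\in S_t$ adds the term $-m(z_0,t)(\ov z-\ov{z_0})^{-2}$.

\begin{theorem}\label{tM}
Let $q_0\in L^2$ be arbitrary. Then the following statements hold.

1) The set $S$ is closed and lies in a region $|t|\ge c>0$, $|z|\le C|t|$. For every $t$,
\[
\|q(\cdot,t)\|_2^2+\pi\sum_{z\in S_t}m(z,t)=\|q_0\|_2^2 .
\]
In particular, $S_t$ has at most $\|q_0\|_2^2/\pi$ points.

2) In $\R^3\setminus S$ we have $q\in L^4_{\rm loc}$, $\varphi\in L^2_{\rm loc}$, and (\ref{ds}) holds there in the sense of distributions. The maps $t\mapsto q(\cdot,t)\in L^2$ and $t\mapsto\mu_t$ are weakly continuous on $\R$. On the largest interval around $t=0$ where $S_t=\emptyset$, the function $q$ is the maximal strong solution.

3) If $q_0^n\to q_0$ in $L^2$, then $q^n\to q$ in $L^4_{\rm loc}(\R^3\setminus S)$. For every $t$, $q^n(\cdot,t)\to q(\cdot,t)$ and $\mu^n_t\to\mu_t$ weakly. If $S_t=\emptyset$, then $q^n(\cdot,t)\to q(\cdot,t)$ in $L^2$.

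4) If $q_0$ is a Schwartz function, then $(q,\varphi)$ is infinitely smooth outside $S$ and does not extend smoothly to any point of $S$. For fixed $(z,t)\notin S$, the solution with data $aq_0$ continues meromorphically from small $a>0$ to $a\in\C$, and the continuation equals $(q,\varphi)$ at $a=1$.

5) Define $q_\infty\in L^2$ by $\widehat{q_\infty}=\F q_0$. For every bounded continuous function $f$, as $t\to\pm\infty$,
\[
\int f\Big(\frac z{4t}\Big)|q-U(t)q_\infty|^2d\sigma+\pi\sum_{z\in S_t}m(z,t)f\Big(\frac z{4t}\Big)\longrightarrow\pi\sum_{k\in\E(q_0)}m(k)f(k).
\]
\end{theorem}

Let $\mathcal G$ be the set of $q_0\in L^2$ for which the strong solution exists on $\R$ and {\it scatters}, i.e., $U(-t)q(\cdot,t)$ converges in $L^2$ as $t\to\pm\infty$.

\begin{theorem}\label{tG}
1) $q_0\in\mathcal G$ if and only if the set $\Sigma(q_0)=\{(k,s):\ker\D_{\theta_{k,s}q_0}\ne0\}$ is empty. In particular, $\mathcal G$ contains all $q_0$ with $\|q_0\|_2^2<\pi$.

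2) $\mathcal G$ is open and dense in $L^2$. Moreover, let $X$ be a real subspace of the Schwartz space that is dense in $L^2$. For every Schwartz function $q_0$, there is a finite-dimensional subspace $V\subset X$ such that $q_0+w\in\mathcal G$ for almost every small $w\in V$.
\end{theorem}

{\bf Remark.} By Theorem \ref{tG} and statement 3 of Theorem \ref{tM}, formula (\ref{sol}) is the only extension of the regular flow that is continuous from $L^2$ to $L^2$ with the weak topology. By statement 4, it gives the solution of \cite{lv} under Condition $Q(R)$.

{\bf Remark.} The constants are sharp. The potential $u_n=nz^{n-1}(1+|z|^{2n})^{-1}$ has mass $\pi n$, and $(1,z^n)(1+|z|^{2n})^{-1}\in\ker\D_{u_n}$. Hence $m(0)=n$ by (\ref{mult}) and (\ref{planch}). The solution with $q_0=\theta_{0,-s}u_n$ loses all its mass at the point $z=0$, $t=-1/(8s)$. For $n=1$, this is Ozawa's solution.

One might expect $S$ itself to be finite, as in this example. This is false, even in the class considered in \cite{lv}.

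\begin{theorem}\label{tS}
Let $0<t_1<t_2$ and $\varepsilon>0$, and let $\mathcal T\subset[t_1,t_2]$ be any closed set. There is a function $q_0$, satisfying Condition $Q(R)$ for all $R$, such that $\|q_0\|_2^2<\pi+\varepsilon$ and $S\cap\{t_1\le t\le t_2\}=\{0\}\times\mathcal T$.
\end{theorem}

Thus mass can be missing during a whole interval of time, and the point masses in (\ref{phi}) cannot be omitted.

Formula (\ref{sol}) involves only the direct scattering problem, so no inverse problem with exceptional points has to be solved. The main difficulty is Theorem \ref{tP}. For $u\in L^2$, the determinant whose zeros form $\E(u)$ is known only to be continuous, and we must show that its zeros are nevertheless isolated and of even integer order.

\section{Exceptional points and the Plancherel identity}

\subsection{The determinant and the scattering data}

\begin{lemma}\label{l1}
a) If $u\in L^2$, then $\|K_{\theta_{k,s}u}\|\to0$ as $|k|+|s|\to\infty$. In particular, $\Sigma(u)$ and $\E(u)$ are compact.

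b) Let $\|u\|_2,\|u'\|_2\le\rho$. For almost every $k$ at which $(I+K_{\theta_ku})^{-1}$ and $(I+K_{\theta_ku'})^{-1}$ have norms at most $\rho$,
\begin{equation}\label{lip}
|\F u|\le C_\rho\M\widehat u,\qquad |\F u-\F u'|\le C_\rho\big[\M(\widehat u-\widehat{u'})+\|u-u'\|_2(\M\widehat u+\M\widehat{u'})\big].
\end{equation}
\end{lemma}

{\bf Proof.} If $f\in C_0^\infty$, then $U(t)f$ is uniformly bounded, and (\ref{lin}) gives
\begin{equation}\label{disp}
\sup_k\Big|\int\theta_{k,s}f\,d\sigma\Big|\le C_f|s|^{-1}.
\end{equation}
Together with the Riemann-Lebesgue lemma, this shows that multiplication by $\theta=\theta_{k,s}$ tends to zero in the weak operator topology of $L^4$. In the product $K_{\theta u}=(\partial^{-1}u)\,\theta\,(\dbar^{-1}\ov u)\,\ov\theta$, it stands between two fixed compact operators. This proves a). Statement b) follows from (\ref{F}), (\ref{nrt}), the H\"older inequality and the resolvent identity. \qed

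Cwikel's theorem \cite[Theorem 4.2]{simon} states that $f(x)g(-i\nabla)$ belongs to the weak Schatten class $\mathfrak S_{p,\infty}$, with norm at most $C\|f\|_p\|g\|_{p,\infty}$, when $2<p<\infty$. We apply it with $p=4$ to $|v|^{1/2}|\nabla|^{-1/2}$. It follows that, as operators in $\dot H^{1/2}$,
\[
\|A_v\|_{\mathfrak S_3}\le C\|v\|_2,\qquad \|K_v\|_{\mathfrak S_{3/2}}\le C\|v\|_2^2 .
\]
Since $A_v$ maps $L^4$ into $W\subset\dot H^{1/2}\subset L^4$, its nonzero eigenvalues and their multiplicities are the same in all three spaces. The eigenvalues of $A_v$ come in pairs $\pm\lambda$, and the numbers $-\lambda^2$ are the eigenvalues of $K_v$. So we can define, using the regularized determinants of \cite[Chapter 9]{simon},
\[
\tau(k)=\tau_u(k)={\det}_2(I+K_v)={\det}_3(I-A_v),\qquad v=\theta_ku .
\]
The function $\tau$ is continuous and vanishes exactly on $\E(u)$. It is real because $A_v$ commutes with $J$. If $u_n\to u$ in $L^2$, then $\tau_{u_n}\to\tau_u$ uniformly, since $\det_3$ is Lipschitz on bounded sets. Finally, $\tau(k)\to1$ as $k\to\infty$, because the eigenvalues of $K_v$ tend to zero uniformly and are bounded in $\ell^{3/2}$.

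The next lemma is a form of the standard dressing argument \cite{sung}, combined with the computation in \cite[Section 3]{perry}.

\begin{lemma}\label{l2}
Let $u$ be a Schwartz function, $v=\theta_{k,s}u$, and
\[
p(k,s)=\F(\theta_{0,s}u)(k),\qquad \alpha=-\frac1\pi\int\ov v(I+K_v)^{-1}\partial^{-1}v\,d\sigma,\qquad \alpha_0=-\frac1\pi\int\ov v\,\partial^{-1}v\,d\sigma .
\]
Outside $\Sigma(u)$, the functions $p$ and $\alpha$ are smooth, and
\begin{equation}\label{dress}
\dbar_k\alpha=|p|^2,\qquad \partial_sp=(\dbar_k^2-\partial_k^2)p+2p(\Phi-\ov\Phi),\qquad\text{where }\Phi=\dbar_k\ov\alpha .
\end{equation}
For $s=0$, we have $\dbar_k\alpha_0=|\widehat u|^2$, $\alpha_0\to0$ as $k\to\infty$, and outside $\E(u)$
\begin{equation}\label{logtau}
\partial_k\log|\tau|=\alpha-\alpha_0,\qquad \partial_k\dbar_k\log|\tau|=|\F u|^2-|\widehat u|^2 .
\end{equation}
\end{lemma}

{\bf Proof.} Let $Q=Q_v$ and $T=Q+Q(I-A_v)^{-1}D^{-1}Q$. This operator maps functions of polynomial growth to rapidly decaying ones, and it depends smoothly on $(k,s)\notin\Sigma(u)$. Put $T_{ab}=\frac1\pi\int Z^aT(Z^b)d\sigma$. Solving the system for the first column and using $J$ for the second, we find
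\[
T_{00}=\begin{pmatrix}\alpha&-\ov p\\ p&\ov\alpha\end{pmatrix}.
\]
We have $Q=e^FQ_ue^{-F}$ with $F=\diag(k,\ov k)Z+sZ^2$. If a dot denotes a derivative in a parameter, then $\dot Q=[\dot F,Q]$, and therefore
\[
\dot T=(I+TD^{-1})\dot Q(I+D^{-1}T)=[\dot F,T]-T[\dot F,D^{-1}]T .
\]
Note that $[Z,D^{-1}]f=\frac1\pi\int f$ and $[Z^2,D^{-1}]f=\frac Z\pi\int f+\frac1\pi\int Zf$. With $E_1=\diag(1,0)$ and $E_2=\diag(0,1)$, we obtain
\begin{align*}
\partial_kT_{ab}&=E_1T_{a+1,b}-T_{a,b+1}E_1-T_{a0}E_1T_{0b},\\
\dbar_kT_{ab}&=E_2T_{a+1,b}-T_{a,b+1}E_2-T_{a0}E_2T_{0b},\\
\partial_sT_{00}&=T_{20}-T_{02}-T_{01}T_{00}-T_{00}T_{10}.
\end{align*}
Write $X,X',Y,Y'$ for $T_{10},T_{20},T_{01},T_{02}$. Taking matrix entries, we get $\dbar_k\alpha=|p|^2$ and
\begin{align*}
\partial_kp&=-Y_{21}-\alpha p,&\partial_kY_{21}&=-Y'_{21}-pY_{11},&\partial_k\alpha&=X_{11}-Y_{11}-\alpha^2,\\
\dbar_kp&=X_{21}-\ov\alpha p,&\dbar_kX_{21}&=X'_{21}-pX_{22},&\dbar_k\ov\alpha&=X_{22}-Y_{22}-\ov\alpha^2,
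\end{align*}
\[
\partial_sp=X'_{21}-Y'_{21}-\alpha Y_{21}-\ov\alpha X_{21}-p(X_{11}+Y_{22}).
\]
Hence
\[
(\dbar_k^2-\partial_k^2)p=X'_{21}-Y'_{21}-\alpha Y_{21}-\ov\alpha X_{21}-p(X_{22}+Y_{11}+\alpha^2-\ov\alpha^2+\Phi-\ov\Phi).
\]
Subtracting the last two lines gives (\ref{dress}).

Now let $s=0$. The same commutator identity gives $\dbar_k\alpha_0=|\widehat u|^2$ and $(\partial_kK_v)f=-\frac1\pi(\partial^{-1}v)\int\ov vf$. Thus
\[
\partial_k\log|\tau|=\Tr\big[((I+K_v)^{-1}-I)\partial_kK_v\big]=\alpha-\alpha_0,
\]
and (\ref{logtau}) follows. Finally, write $u=u_1u_2$ with $u_1\in L^2$, $u_2\in L^4$. Since $\partial^{-1}u_1$ is compact and $\theta_ku_2\to0$ weakly, $\|\partial^{-1}v\|_4\to0$ as $k\to\infty$. So $\alpha_0\to0$. \qed

\subsection{Behavior at infinity of the elements of the kernel}

The following lemma is proved by the classical Carleman method. The density point argument is that of \cite{fg}.

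\begin{lemma}\label{l3}
Let $v\in L^2$ and $\psi\in\ker\D_v$. If $\psi$ vanishes on a set of positive measure, or if $|z|^n\psi\in L^4$ for all $n\ge0$, then $\psi=0$.
\end{lemma}

{\bf Proof.} We use that $|D\psi|=|v||\psi|$ and that $Z$ commutes with $D$. Choose $r_0$ such that $C_0\|v\|_{L^2(B)}\le\frac12$ for every disk $B$ of radius $2r_0$. Let $B_r=\{|z|<r\}$, and let $\chi_r$ be a standard cut-off function, equal to one on $B_r$ and supported in $B_{2r}$. Suppose that $0$ is a density point of $\{\psi=0\}$. Applying (\ref{hls}) to $\chi_r\psi$ and then the H\"older inequality, we get
\[
\|\psi\|_{L^4(B_r)}\le Cr^{-1}\|\psi\|_{L^{4/3}(B_{2r})}\le o(1)\|\psi\|_{L^4(B_{2r})},\qquad r\to0 .
\]
So $\|\psi\|_{L^4(B_r)}=O(r^n)$ for all $n$, and hence $Z^{-n}\chi_{r_0}\psi\in W$. Now (\ref{hls}) gives $\||z|^{-n}\chi_{r_0}\psi\|_4\le Cr_0^{-n}$ with $C$ independent of $n$. Thus $\psi=0$ in $B_{r_0}$. The same argument applies at every density point, with the same $r_0$, so $\psi=0$.

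Under the second assumption, choose $R$ with $C_0\|v\|_{L^2(|z|>R)}\le\frac12$ and apply (\ref{hls}) to $Z^n\psi$. This gives $\||z|^n\psi\|_4\le CR^n$ for all $n$. So $\psi=0$ for $|z|>R$, and the first case applies. \qed

Therefore every nonzero $\psi\in\ker\D_v$ has an {\it order}, defined as the largest integer $a\ge1$ such that $|z|^{a-1}\psi\in L^4$.

\begin{lemma}\label{l4}
There is an absolute constant $\Lambda>1$ such that the following holds with $R_j=\Lambda^j$. If $\psi\in\ker\D_v$ has order $a$, then there are vectors $c_j\in\C^2$ such that, as $j\to\infty$,
\begin{equation}\label{asy}
|c_j|=R_j^{o(1)},\qquad \|R_j^a\psi(R_j\,\cdot)-Z^{-a}c_j\|_{L^4(|z|>1)}=o(|c_j|).
\end{equation}
The kernel has a basis $\psi^1,J\psi^1,\dots,\psi^d,J\psi^d$ such that the orders $a_l$ of $\psi^l$ satisfy $a_1<\dots<a_d$.
\end{lemma}

{\bf Proof.} Let $f=Z^{a-1}\psi$. Then $f\in W$, $|Df|=|v||f|$ and $|z|f\notin L^4$. Put
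\[
c_j=\frac1\pi\int_{B_{R_j}}Df\,d\sigma,\qquad x_j=|c_j|,\qquad y_j=R_j^{1/2}\|f-Z^{-1}c_j\|_{L^4(|z|>R_j)},
\]
so that $R_j^{1/2}\|f\|_{L^4(|z|>R_j)}\le C(x_j+y_j)$. Below, $\varepsilon_j$ denotes sequences that tend to zero and depend only on $v$ and $\Lambda$. Let $h=D^{-1}(1_{B_{R_j}}Df)$. By (\ref{hls}) and the H\"older inequality,
\[
R_j^{1/2}\|f-h\|_4+|c_{j+1}-c_j|\le\varepsilon_j(x_j+y_j).
\]
In the region $|z|>R_j$, the function $h-Z^{-1}c_j$ is annihilated by $D$ and is $O(|z|^{-2})$. So its $L^4$ norm over $|z|>\Lambda R_j$ is at most $C\Lambda^{-3/2}$ times its norm over $|z|>R_j$. We fix $\Lambda$ so large that $C\Lambda^{-1}\le\frac12\Lambda^{-3/4}$, and obtain
\begin{equation}\label{rec}
y_{j+1}\le\tfrac12\Lambda^{-3/4}y_j+\varepsilon_j(x_j+y_j),\qquad |x_{j+1}-x_j|\le\varepsilon_j(x_j+y_j).
\end{equation}
If $x_j\le y_j$ for all large $j$, then $y_j=O(R_j^{-3/4})$. This gives $\|f\|_{L^4(|z|>R_j)}=O(R_j^{-5/4})$ and $|z|f\in L^4$, which is false. On the other hand, (\ref{rec}) shows that, for $j\ge j_0(v)$, the inequality $y_j<x_j$ implies $y_{j+1}<x_{j+1}$. Hence $y_j<x_j$ for all large $j$. Then (\ref{rec}) gives $y_j/x_j\to0$ and $x_{j+1}/x_j\to1$. Multiplying by $Z^{1-a}$ and rescaling, we get (\ref{asy}).

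Let $N_a$ be the subspace of the kernel on which $|z|^{a-1}\psi\in L^4$. It is $J$-invariant, so $\dim N_a/N_{a+1}$ is even. It remains to show that this dimension is at most two. Otherwise, there is a three-dimensional space whose nonzero elements all have order $a$. The condition $y_j<x_j$ is open in $\psi$ and persists as $j\ge j_0$ grows. By compactness, it holds for some $j$ on the whole unit sphere of this space. This is impossible, since the linear map $\psi\mapsto c_j\in\C^2$ has a kernel there. \qed

Let $k\in\E(u)$ and $v=\theta_ku$. The kernels of $\D_v$ and $\D_{\ov v}$ have the same dimension $2d$. Let $a_l$ and $b_l$ be the orders given by Lemma \ref{l4} for these two kernels. We define
\begin{equation}\label{mult}
m(k)=\sum_{l=1}^d(a_l+b_l-1)\ \ge\ d^2 .
\end{equation}
The same expression gives the order of vanishing of the KP $\tau$-function in terms of the Frobenius coordinates of a partition, cf.\ \cite{sw}.

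\subsection{The zeros of the determinant}

We first describe a finite-dimensional reduction. Let $\D=\D_u$, and let $\psi^i$ and $\xi^i$, $1\le i\le2d$, be bases of $\ker\D_u$ and $\ker\D_{\ov u}$. Choose $\eta_i,\eta_i'\in L^{4/3}$ with $\langle\xi^i,\eta_j\rangle=\langle\eta_i',\psi^j\rangle=\delta_{ij}$, and put $N=\sum\eta_i\langle\eta_i',\cdot\rangle$. Then $\D+N$ is invertible. Its inverse $G$ satisfies $G\eta_j=\psi^j$ and $\langle\eta_i',Gf\rangle=\langle\xi^i,f\rangle$. For a matrix function $P$ that is small in $L^2$, define
\begin{equation}\label{Mdef}
M(P)_{ij}=\delta_{ij}-\langle\eta_i',(\D+N+P)^{-1}\eta_j\rangle=\langle\xi^i,P(I+GP)^{-1}\psi^j\rangle .
\end{equation}
The map $f\mapsto(\langle\eta_i',f\rangle)_i$ identifies $\ker(\D+P)$ with $\ker M(P)$, and
\begin{equation}\label{Mdet}
\det M(P)=\det\big((\D+P+N)^{-1}(\D+P)\big).
\end{equation}

\begin{lemma}\label{l5}
If $u\in L^2$ and $k_0\in\E(u)$, then $|\tau(k)|=|k-k_0|^{2m(k_0)+o(1)}$ as $k\to k_0$.
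\end{lemma}

{\bf Proof.} Replacing $u$ by $\theta_{k_0}u$, we may assume that $k_0=0$. Let $L=\D_{\theta_ku}$, $A=A_{\theta_ku}$, $P^0_k=L-\D$, and $Y=D^{-1}N$. Then $\|P_k^0\|_2\to0$ as $k\to0$. We have
\[
{\det}_3(I-A)={\det}_3(I-A+Y)\,\det\big((I-A+Y)^{-1}(I-A)\big)\,e^{\Tr(Y+AY-Y^2/2)} .
\]
This follows from the definition of $\det_3$ for trace class $A$, and by continuity in general. By (\ref{Mdet}), $|\tau(k)|\asymp|\det M(P_k^0)|$ for small $k$.

{\it A gauge transformation.} Fix a small $\varepsilon_0>0$. For small $k\neq0$, choose $R=R_j$ with $\varepsilon_0/\Lambda<|k|R\le\varepsilon_0$. Let $\chi\in C_0^\infty$ be real and equal to one on $B_2$, and put
\[
g=\exp\big(\chi(z/R)\diag(kz,\ov{kz})\big).
\]
Then $\|g-I\|_\infty\le C\varepsilon_0$ and $g^{-1}Lg=\D+P_k$, where
\[
P_k=\diag\big(kz\,\dbar[\chi(z/R)],\ \ov{kz}\,\partial[\chi(z/R)]\big)+Q_{u-u'} .
\]
Here $|u'|=|u|$, and $u'=u$ on $B_{2R}$. Thus $P_k$ is supported in $|z|>R$, its first term has $L^2$ norm at most $C\varepsilon_0$, and its second term tends to zero in $L^2$. Let $N'=gNg^{-1}$. By (\ref{Mdet}),
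\[
\det M(P_k)=\det\big((L+N')^{-1}L\big)=\det\big(I+(L+N')^{-1}(N-N')\big)\det M(P_k^0).
\]
The operator $N-N'$ has rank at most $4d$ and norm $O(\varepsilon_0)$. Hence $|\tau(k)|\asymp|\det M(P_k)|$.

{\it Rescaling.} We use the bases from Lemma \ref{l4}. The vectors $c_j$ and $Jc_j$ are orthogonal and have equal lengths. We multiply the pair $(\psi^l,J\psi^l)$ on the right by the matrix $R^{a_l-1/2}(c_j,Jc_j)^{-1}$, whose determinant is $R^{2a_l-1+o(1)}$. By (\ref{asy}), the two new functions, after the isometry $f\mapsto R^{1/2}f(R\,\cdot)$ of $L^4$, converge in $L^4(|z|>1)$ to the columns of $Z^{-a_l}$. We treat $\ker\D_{\ov u}$ in the same way. Let $\widetilde M_k$ be the matrix $M(P_k)$ in the new bases. Then
\[
|\det\widetilde M_k|=R^{2m(0)+o(1)}|\det M(P_k)| .
\]
Since $R\asymp|k|^{-1}$, it suffices to prove that $\widetilde M_k$ has an invertible limit along every sequence $k\to0$ for which $kR$ converges. Let $\lambda\ne0$ be the limit of $kR$.

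The operator $G-D^{-1}=G(Q_u-N)D^{-1}$ is compact from $L^{4/3}$ to $L^4$, so $\|1_{|z|>R}(G-D^{-1})\|\to0$. The operator $D^{-1}$ is invariant under the rescaling, and $RP_k(R\,\cdot)\to\diag(V,\ov V)$ in $L^2$, where $V=\lambda z\dbar\chi$. Expanding (\ref{Mdef}) in the Neumann series, we see that $\widetilde M_k$ converges. The limit is the direct sum of the matrix $(C_{b_ia_l})_{i,l=1}^d$ and its conjugate, where
\[
C_{ba}=\int z^{-b}Vf_a\,d\sigma,\qquad f_a=z^{-a}-\dbar^{-1}(Vf_a).
\]

{\it The limit matrix.} The last equation has the explicit solution
\[
f_a=e^{-\lambda z\chi}\sum_{j=0}^{a-1}\frac{\lambda^jz^{j-a}}{j!}.
\]
Indeed, $\dbar f_a=-Vf_a$ for $z\ne0$, and $f_a-z^{-a}$ is holomorphic near zero and is $O(1/z)$ at infinity. Expanding $\dbar^{-1}(Vf_a)$ at $z=0$, we see that $C_{ba}/\pi$ is the coefficient of $z^{b-1}$ in $f_a$. With $n=a+b-1$, this gives
\[
C_{ba}=\pi\lambda^n\sum_{j=0}^{a-1}\frac{(-1)^{n-j}}{j!\,(n-j)!}=\frac{\pi(-1)^b\lambda^{a+b-1}}{(a-1)!\,(b-1)!}\cdot\frac1{a+b-1}.
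\]
Up to nonzero factors in rows and columns, $(C_{b_ia_l})$ is the Cauchy matrix $\big(1/(a_l+b_i-1)\big)$. It is invertible because the $a_l$ are distinct and the $b_i$ are distinct. \qed

\subsection{Proof of Theorem \ref{tP}}

The set $\E(u)$ is compact by Lemma \ref{l1} and discrete by Lemma \ref{l5}. So it is finite, and $\tau>0$ outside it.

Let $u_n\to u$ in $L^2$. Outside any neighborhood of $\E(u)$, the operators $(I+K_{\theta_ku_n})^{-1}$ are uniformly bounded for large $n$. By (\ref{lip}), $\F u_n\to\F u$ in $L^2$ there. Taking $u_n\in C_0^\infty$, we see that the second identity in (\ref{logtau}) holds for $u$ in the sense of distributions outside $\E(u)$.

Let $B$ be a small disk centered at $k_0\in\E(u)$, and let $H=\frac2\pi\log|\cdot|*(1_B|\widehat u|^2)$. The function $\log\tau+H$ is subharmonic in $B\setminus\{k_0\}$ and bounded above. Hence it is subharmonic in $B$. In particular, $\F u\in L^2$ near $k_0$, and
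\[
\partial\dbar(\log\tau+H)=|\F u|^2+\nu\delta_{k_0}\quad\text{in }B
\]
for some $\nu\ge0$. As $r\to0$, the mean of $\log\tau+H$ over the circle $|k-k_0|=r$ is $(2\nu/\pi+o(1))\log r$, and the mean of $H$ is $o(|\log r|)$. Lemma \ref{l5} gives $\nu=\pi m(k_0)$. Therefore
\begin{equation}\label{riesz}
\partial\dbar\log\tau=\mu[u]-|\widehat u|^2\quad\text{in }\C .
\end{equation}
Let $\ell(r)$ be the mean of $\log\tau$ over $|k|=r$. By (\ref{riesz}), $r\ell'(r)\to\frac2\pi(\mu[u](\C)-\|u\|_2^2)$ as $r\to\infty$. This limit is zero, since $\ell(r)\to0$. This proves (\ref{planch}).

The weak convergence of $\F u_n$ follows, since these functions are bounded in $L^2$. Let $f\in C_0^\infty$ be constant near each point of $\E(u)$. Then (\ref{riesz}) and the uniform convergence of $\tau_{u_n}$ give $\int f\,d\mu[u_n]\to\int f\,d\mu[u]$. Such $f$ are dense among the continuous functions that vanish at infinity, and the total masses converge. Hence $\mu[u_n]\to\mu[u]$ weakly. \qed

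\section{Proof of Theorem \ref{tM}}

{\bf Statements 1 and 3.} The set $S$ is the image of $\Sigma(q_0)\cap\{s\ne0\}$ under the map $z=-k/(2s)$, $t=-1/(8s)$. The measure $\mu_t$ is the image of $\mu[\theta_{0,s}q_0]$ under $k\mapsto4tk$. So statement 1 follows from Lemma \ref{l1}a and (\ref{planch}). Theorem \ref{tP} also gives the assertions of statement 3 that concern a fixed $t$. Since $\theta_{0,s}q_0$ is continuous in $s$ with values in $L^2$, it shows as well that $q(\cdot,t)$ and $\mu_t$ are weakly continuous at $t\ne0$, and that $q(\cdot,t)$ is strongly continuous at such $t$ if $S_t=\emptyset$.

Let $\Omega\subset\R^3\setminus S$ be a compact set or a closed strip $\C\times[t',t'']$. By Lemma \ref{l1}a, the operators $(I+K_{\theta_{k,s}q_0'})^{-1}$ are uniformly bounded for $(z,t)\in\Omega$, $t\neq0$, and $q_0'$ close to $q_0$. The operator $\M$ commutes with dilations. Hence (\ref{lip}) and (\ref{lin}) imply that, in $\Omega$,
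\begin{equation}\label{pt}
\begin{gathered}
|q|\le C\M U(t)q_0,\\
|q-q'|\le C\big[\M U(t)(q_0-q_0')+\|q_0-q_0'\|_2(\M U(t)q_0+\M U(t)q_0')\big].
\end{gathered}
\end{equation}
The Strichartz estimate $\|U(t)f\|_{L^4(\R^3)}\le C\|f\|_2$ (see \cite{gs}) shows that $q\in L^4(\Omega)$ and $\|q-q'\|_{L^4(\Omega)}\le C\|q_0-q_0'\|_2$. This completes the proof of statement 3.

{\bf The equation for Schwartz data.} We first show that, in the setting of Lemma \ref{l2} with $s=0$,
\begin{equation}\label{PhiB}
\Phi=\mathbf B\mu[u]\quad\text{outside }\E(u).
\end{equation}
By (\ref{logtau}), the distribution $\widetilde\Phi=\dbar(\dbar\log\tau+\ov{\alpha_0})$ equals $\Phi$ outside $\E(u)$. By (\ref{riesz}), $\partial\widetilde\Phi=\dbar\mu[u]$. So the convolution of $\widetilde\Phi-\mathbf B\mu[u]$ with any test function is antiholomorphic. It vanishes at infinity, because $\log\tau$ and $\alpha_0$ do, and by the Riemann-Lebesgue lemma for the term with $\mathbf B$. This proves (\ref{PhiB}).

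Now let $p$ and $\Phi$ be the functions of Lemma \ref{l2} for $u=q_0$. We apply (\ref{PhiB}) to $\theta_{0,s}q_0$. Since $\mathbf B$ commutes with real dilations,
\begin{equation}\label{qp}
q=\Gamma\,p(k,s),\qquad \varphi=(4t)^{-2}\,\Phi(k,s)\qquad\text{for }(z,t)\notin S,\ t\ne0 .
\end{equation}
So $q$ and $\varphi$ are smooth there. We have $2i\partial_x\partial_y=2(\dbar^2-\partial^2)$, and $\Gamma$ solves the linear equation. Moreover, $\partial\Gamma=k\Gamma$ and $\dbar\Gamma=-\ov k\Gamma$. Therefore the first order derivatives of $p$ in $k$ cancel, and (\ref{dress}) gives
\[
q_t-2iq_{xy}=\frac\Gamma{8t^2}\big(\partial_sp-(\dbar_k^2-\partial_k^2)p\big)=4q(\varphi-\ov\varphi).
\]

{\bf The equation for general data.} The equation $\partial\varphi=\dbar|q|^2$ holds outside $S$ by (\ref{phi}). Let $q_0^n\in C_0^\infty$ converge to $q_0$. Let $B$ be a disk and $I$ an interval such that the closure of $2B\times I$ does not meet $S$. Take $\chi\in C_0^\infty(2B)$ equal to one near $\ov B$. For large $n$ and $t\in I$,
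\[
\varphi^n=\mathbf B(\chi|q^n|^2)+\mathbf B((1-\chi)\mu_t^n).
\]
The first term converges in $L^2(\C\times I)$ by statement 3. For $z\in B$, the second term is the integral of the bounded continuous function $-(1-\chi(z'))/(\pi(\ov z-\ov{z'})^2)$ against $\mu^n_t$. So it converges pointwise and boundedly. Thus $\varphi^n\to\varphi$ in $L^2_{\rm loc}(\R^3\setminus S)$, and we can pass to the limit in (\ref{ds}) for $t\ne0$.

{\bf The initial condition.} We claim that $q(\cdot,t)\to q_0$ in $L^2$ as $t\to0$. By (\ref{pt}), we may assume that $q_0\in C_0^\infty(B)$ for some disk $B$. For small $t$ we have $\|q(\cdot,t)\|_2=\|q_0\|_2$, so it is enough to show that $q-U(t)q_0\to0$ in $L^2_{\rm loc}$.

Let $v=\theta_{k,s}q_0$. By Lemma \ref{l1}a and (\ref{nrt}), replacing $(I+K_v)^{-1}$ by $I$ in (\ref{F}) changes $q$ by $o(1)\M U(t)q_0$. This error tends to zero in $L^2$. The remaining part of $q-U(t)q_0$ is bounded by
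\begin{equation}\label{cubic}
C|t|^{-1}\|\dbar^{-1}v\|_{L^2(B)}\|\partial^{-1}v\|_{L^2(B)} .
\end{equation}
By (\ref{disp}), $|\widehat v|\le C|t|$. We split $v$ into the parts with frequencies below $1$, between $1$ and $1/|t|$, and above $1/|t|$. Their contributions to each norm in (\ref{cubic}) are $O(|t|)$, $O(|t|\,|\log|t||^{1/2})$ and $O(|t|)$. So (\ref{cubic}) is $O(|t\log|t||)$ uniformly in $z$, and the claim follows.

Since $q$ is continuous in $L^2$ at $t=0$, the equation holds across $t=0$. Hence $q$ is the strong solution on the largest interval around zero where $S_t=\emptyset$. At a finite endpoint of this interval, $S_t\ne\emptyset$ because $\Sigma(q_0)$ is compact. The weak limit of $q$ at that endpoint has norm less than $\|q_0\|_2$. So there is no strong limit, and the strong solution cannot be continued. Statement 2 is proved.

{\bf Statement 4.} Smoothness for $t\ne0$ was shown above. The inequality $\|q\mathbf B|q|^2\|_{H^n}\le C_n\|q\|_{H^2}^2\|q\|_{H^n}$, $n\ge2$, and the contraction principle give a solution near $t=0$ that belongs to all $H^n$. It equals $q$ by uniqueness. If $z_0\in S_t$ and $q(\cdot,t)$ extends smoothly to $z_0$, then $\mathbf B|q|^2$ is smooth near $z_0$, and $\varphi$ is unbounded there by (\ref{phi}).

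Replacing $q_0$ by $aq_0$ with real $a$ replaces the operator $T$ of Lemma \ref{l2} by $aQ+a^2Q(I-aA_v)^{-1}D^{-1}Q$. By the analytic Fredholm theorem, this operator is meromorphic in $a\in\C$, and it is regular at $a=1$ if $(z,t)\notin S$. Both $p$ and $\Phi$ are polynomials in the entries of the matrices $T_{ab}$. It remains to use (\ref{qp}).

{\bf Statement 5.} Put $u_s=\theta_{0,s}q_0$ and $g_s=\widehat{\theta_{0,s}q_\infty}$. The left-hand side of the statement equals
\[
\int f\,d\mu[u_s]-\int f\cdot2\,{\rm Re}(\ov{g_s}\,\F u_s)\,d\sigma+\int f|g_s|^2d\sigma .
\]
As $s\to0$, we have $g_s\to\F q_0$ strongly, while $\F u_s\to\F q_0$ and $\mu[u_s]\to\mu[q_0]$ weakly. Hence the limit is $\int f\,d\mu[q_0]-\int f|\F q_0|^2d\sigma$. \qed

\section{Proof of Theorem \ref{tG}}

By Theorem \ref{tM}, the strong solution is global if and only if $S=\emptyset$. Suppose that this is the case. If $\E(q_0)=\emptyset$, then statement 5 with $f=1$ gives scattering. Conversely, suppose that $q-U(t)q_+\to0$ in $L^2$ as $t\to\infty$. Then $\F u_s\to\widehat{q_+}$, so $q_+=q_\infty$, and statement 5 gives $\E(q_0)=\emptyset$. Hence $q_0\in\mathcal G$ if and only if $\Sigma(q_0)=\emptyset$. By (\ref{planch}), this holds when $\|q_0\|_2^2<\pi$. If $\Sigma(q_0)=\emptyset$, then the operators $(I+K_{\theta_{k,s}q_0})^{-1}$ are uniformly bounded by Lemma \ref{l1}a. So $\mathcal G$ is open.

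Density comes from a count of dimensions: a nontrivial kernel imposes four real conditions, and there are only three parameters $(k,s)$. The next lemma makes this precise. The products that appear in it are those of the Weierstrass representation of surfaces in $\R^4$, see \cite{tai}.

\begin{lemma}\label{l6}
Let $v\in L^2$, $0\ne\psi\in\ker\D_v$, and let $X'$ be a dense real subspace of $L^2$. Then
\[
{\rm Ran}\,\D_v+\{Q_w\psi:w\in X'\}=L^{4/3}.
\]
\end{lemma}

{\bf Proof.} The left-hand side contains a closed subspace of finite codimension, so it is closed. If it is proper, it is annihilated by ${\rm Re}\langle\xi,\cdot\rangle$ for some nonzero $\xi\in L^4$, and then $\xi\in\ker\D_{\ov v}$. Put
\[
\Omega_1=\xi_2\psi_1-\ov{\xi_1\psi_2},\qquad \Omega_2=\xi_1\psi_1+\ov{\xi_2\psi_2}.
\]
These functions belong to $L^2$, and $|\Omega_1|^2+|\Omega_2|^2=|\xi|^2|\psi|^2$. Since ${\rm Re}\langle\xi,Q_w\psi\rangle={\rm Re}\int w\Omega_1d\sigma$, we have $\Omega_1=0$. The equations for $\psi$ and $\xi$ give $\dbar\Omega_2=\ov{v\Omega_1}-v\Omega_1=0$. So $\Omega_2$ is an entire function in $L^2$, and $\Omega_2=0$. Thus $|\xi||\psi|=0$ almost everywhere, which contradicts Lemma \ref{l3}. \qed

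Let $q_0$ be a Schwartz function and $V\subset X$ a finite-dimensional subspace. Consider the smooth map
\[
\Psi:V\times\R^3\times(W\setminus\{0\})\to L^{4/3},\qquad \Psi(w,k,s,\psi)=\D_{\theta_{k,s}(q_0+w)}\psi .
\]
If $\Psi(w_n,k_n,s_n,\psi_n)=0$, $w_n\to0$ and $\|\psi_n\|_W=1$, then $(k_n,s_n)$ is bounded by Lemma \ref{l1}a. By compactness of the operators $A_v$, a subsequence converges to a zero of $\Psi$ with $w=0$. In particular, the normalized zeros with $w=0$ form a compact set.

Surjectivity is an open condition, and the cokernels are finite-dimensional. So, by Lemma \ref{l6}, we can choose $V$ such that $d\Psi$ is surjective on this compact set. Then $d\Psi$ is surjective at all zeros with $\|w\|<r$, for some $r>0$. Since $\D_v$ has index zero, these zeros form a smooth separable manifold of dimension $\dim V+3$.

At each point, the tangent space of this manifold contains $\ker\D_{\theta_{k,s}(q_0+w)}$. This kernel has real dimension at least four, and it is annihilated by the projection to $V$. So the projection has rank at most $\dim V-1$ everywhere. By Sard's theorem, its image has measure zero. This image is the set of $w$ with $\|w\|<r$ and $\Sigma(q_0+w)\ne\emptyset$. \qed

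\section{Proof of Theorem \ref{tS}}

{\bf Reduction to Lemma \ref{l7}.} We may assume that $\varepsilon<\pi$.

\begin{lemma}\label{l7}
For each closed set $\mathcal T'\subset[-1,1]$, there are a number $\delta>0$ and an even function $u$ such that $u$ satisfies Condition $Q(R)$ for all $R$, $\|u\|_2^2<\pi+\varepsilon$, and, for $|\varsigma|\le1$,
\[
\ker\D_{e^{i\delta\varsigma xy}u}\ne0\quad\Longleftrightarrow\quad\varsigma\in\mathcal T' .
\]
\end{lemma}

Note that $e^{i\delta\varsigma xy}=\theta_{0,s}$ with $s=-\delta\varsigma/4$. The set $\E(\theta_{0,s}u)$ is symmetric under $k\mapsto-k$, and it has at most one point by (\ref{planch}). So it is either $\{0\}$ or empty. For $q_0=\theta_{0,-s_0}\lambda u(\lambda z)$, $\lambda>0$, we have
\[
\Sigma(q_0)=\{(\lambda k,s_0+\lambda^2s):(k,s)\in\Sigma(u)\}.
\]
We choose $s_0$ and $\lambda$ so that the segment $|\varsigma|\le1$ corresponds to $-\frac1{8t_1}\le s\le-\frac1{8t_2}$. This affine correspondence does not depend on $\delta$. Taking for $\mathcal T'$ the set that corresponds to $\mathcal T$, we obtain the theorem. It remains to prove the lemma.

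\subsection{Reduction to one real equation}

The lump $\int_0^\infty e^{-b}e^{-b|z|^2}db$ is an $L^2$-limit of positive finite combinations $v$ of centered Gaussians. For the lump, $-1$ is an eigenvalue of $K$. So $K_v$ has an eigenvalue close to $-1$ when $v$ is close to the lump. This eigenvalue is real, since $K_v$ has the same nonzero eigenvalues as $-H^*H$, where $H=v^{1/2}\dbar^{-1}v^{1/2}$ acts in $L^2$. Multiplying $v$ by a constant close to one, we get a positive combination $u_0$ of centered Gaussians with $\|u_0\|_2^2<\pi+\varepsilon$ and $\ker\D_{u_0}\ne0$. By (\ref{planch}) and (\ref{mult}), $d=a_1=1$.

Call $v$ {\it symmetric} if $v(-z)=v(z)$ and $v(\ov z)=\ov{v(z)}$. Let
\[
\Pi\psi(z)=(\psi_1(-z),-\psi_2(-z)),\qquad \mathcal R\psi(z)=\ov{\psi(\ov z)} .
\]
The operators $D$, $J$ and $Q_v$, for symmetric $v$, anticommute with $\Pi$ and commute with $\mathcal R$. Hence $\ker\D_{u_0}$ has a basis $\psi$, $\xi=-J\psi$ with $\Pi\psi=\mathcal R\psi=\psi$. The function $\psi=D^{-1}Q_{u_0}\psi$ is bounded and equals $Z^{-1}c+O(|z|^{-2})$ at infinity. Here $c\ne0$ because $a_1=1$, and we normalize $\psi$ so that $|c|=1$. With $\langle z\rangle=1+|z|$, we have
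\begin{equation}\label{psib}
|\psi|=|\xi|\le C\langle z\rangle^{-1},\qquad \big||\psi|^2-|z|^{-2}\big|\le C|z|^{-3}.
\end{equation}

We use the reduction (\ref{Mdef}) with $(\psi^1,\psi^2)=(\psi,\xi)$ and $(\xi^1,\xi^2)=(\xi,\psi)$. We take $\eta_i=c'1_{B_1}\ov{\xi^i}$ and $\eta_i'=c'1_{B_1}\ov{\psi^i}$, where $1/c'=\int_{B_1}|\psi|^2d\sigma$. Then $G$ anticommutes with $\Pi$ and commutes with $\mathcal R$. So, for small symmetric $v$ and $P=-Q_v$, the matrix $M(P)$ is diagonal. Its kernel has even dimension. Therefore $\ker\D_{u_0+v}\ne0$ if and only if the number
\begin{equation}\label{M11}
M_{11}=\int v|\psi|^2d\sigma+\sum_{n\ge2}(-1)^{n-1}\langle\xi,P(GP)^{n-1}\psi\rangle
\end{equation}
vanishes. To write the first term in this form, we used that $|\psi_1|$ and $|\psi_2|$ are invariant under $z\mapsto\ov z$. All the terms are real, due to $\mathcal R$.

The integral kernel of $G$ satisfies
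\begin{equation}\label{Gb}
|G(z,z')|\le C|z-z'|^{-1}.
\end{equation}
Indeed, $G=D^{-1}-D^{-1}YD^{-1}+D^{-1}YGYD^{-1}$ with $Y=N-Q_{u_0}$. The kernel of $D^{-1}Q_{u_0}D^{-1}$ satisfies (\ref{Gb}) because
\[
\frac{|z-z'|}{|z-\zeta||\zeta-z'|}\le\frac1{|z-\zeta|}+\frac1{|\zeta-z'|}.
\]
The other two corrections have kernels bounded by $C\langle z\rangle^{-1}\langle z'\rangle^{-1}$. To see this, note that $Y$ and its transpose map the kernel of $D^{-1}$ with pole at $z$ to a function with $L^{4/3}$ norm at most $C\langle z\rangle^{-1}$.

\subsection{Solution of the equation}

Let $\omega(\lambda)=\exp(|\lambda|^{2/3})$, $\lambda\in\R$. Let $\mathcal A$ be the Banach algebra of functions $h(\varsigma)=\int e^{i\varsigma\lambda}d\nu(\lambda)$ with the norm $\|h\|=\int\omega\,d|\nu|$. By concavity, if $|\lambda_j|$ is the largest of $|\lambda_1|,\dots,|\lambda_n|$, then
\begin{equation}\label{om}
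\omega(\pm\lambda_1\pm\dots\pm\lambda_n)\le\omega(\lambda_j)\prod_{i\ne j}\omega(\lambda_i)^{2/3}.
\end{equation}
Let $\kappa$ be the convolution of $1_{[-2,2]}$ with the uniform probability densities on the segments $|\varsigma|\le j^{-4/3}/4$, $j\ge1$. Then $\kappa\ge0$ is even, has compact support, and equals one on $[-1,1]$. We have $\kappa(\varsigma)=\int e^{i\varsigma\lambda}\beta(\lambda)d\lambda$, where $\beta$ is entire, $\beta$ is real on $\R$, $\int\beta\,d\lambda=1$, and
\[
|\beta(\lambda+i\lambda')|\le Ce^{C|\lambda'|-c|\lambda|^{3/4}} .
\]
A series of translates and dilates of $\kappa$ with small positive coefficients gives a real function $e\in\mathcal A$ whose zero set is exactly $\mathcal T'$.

For real $h\in\mathcal A$, put $g_h=\beta*\nu$. Then $\kappa h=\int e^{i\varsigma\lambda}g_h\,d\lambda$, $g_h(-\lambda)=\ov{g_h(\lambda)}$, and
\[
\int|g_h|\omega\,d\lambda\le C\|h\|,\qquad |g_h(\lambda+i\lambda')|\le C\|h\|e^{C|\lambda'|}/\omega(\lambda).
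\]
For small $\delta>0$, we look for $u$ in the form $u=u_0+w_h$, where
\[
w_h(z)=\delta^2(x^2+y^2)^2\,g_h(\delta xy)\,\beta(\delta(x^2-y^2)).
\]
The function $w_h$ is symmetric and entire in $(x,y)$. After any bounded complex shift, it is $O(e^{-c|z|^{4/3}})$ with $c=c(\delta)>0$. So $u$ satisfies Condition $Q(R)$ for all $R$. The map $z\mapsto(xy,x^2-y^2)$ is two-to-one with Jacobian $2|z|^2$. Using these coordinates, we get, with constants independent of $\delta$,
\begin{gather}
\int e^{i\delta\varsigma xy}w_h|z|^{-2}d\sigma=\kappa(\varsigma)h(\varsigma),\qquad \int|w_h|\,\omega(\delta xy)|z|^{-3}d\sigma\le C\delta^{1/2}\|h\|,\label{w1}\\
\int|w_h|\,\omega(\delta xy)\langle z\rangle^{-2}d\sigma\le C\|h\|,\qquad |w_h|\,\omega(\delta xy)^{2/3}\le\frac{C\|h\|}{(1+\delta|z|^2)^2}.\label{w2}
\end{gather}
In particular, $\|w_h\|_2\le C\delta^{-1/2}\|h\|$.

We substitute into (\ref{M11}) the symmetric function
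\begin{equation}\label{v}
v=\kappa(\varsigma)(e^{i\delta\varsigma xy}-1)u_0+e^{i\delta\varsigma xy}w_h,\qquad \|h\|\le\delta^{3/4}.
\end{equation}
It is small in $L^2$, and $u_0+v=e^{i\delta\varsigma xy}u$ for $|\varsigma|\le1$. For fixed $z$, the first term in (\ref{v}) is an element of $\mathcal A$ with norm
\[
u_0(z)\int|\beta(\lambda-\delta xy)-\beta(\lambda)|\,\omega(\lambda)d\lambda\le C\delta e^{-c|z|^2}.
\]
This majorant satisfies both bounds in (\ref{w2}), without the factors $\omega$ and with $\delta$ in place of $\|h\|$.

Consider a term $\langle\xi,P_1GP_2\cdots GP_n\psi\rangle$ in which each $P_i$ comes either from the first term of (\ref{v}) or from $e^{i\delta\varsigma xy}w_{h_i}$. In the first case, we write $\|h_i\|$ for $\delta$. This term is an integral over $z_1,\dots,z_n$. We estimate the $\mathcal A$-norm of the integrand by (\ref{psib}), (\ref{Gb}) and (\ref{om}), with $\lambda_i=\delta x_iy_i$. This gives a sum over $j$, in which $z_j$ carries the weight $\omega$ and the other variables carry the weight $\omega^{2/3}$. We integrate from both ends of the chain towards $z_j$. Each step uses the second bound in (\ref{w2}) and the inequality
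\[
\int\frac{(1+\delta|z'|^2)^{-2}}{|z-z'|\,\langle z'\rangle}\,d\sigma_{z'}\le\frac1{\langle z\rangle}\int\frac1{(1+\delta|z'|^2)^2}\Big(\frac1{|z-z'|}+\frac1{\langle z'\rangle}\Big)d\sigma_{z'}\le\frac{C\delta^{-1/2}}{\langle z\rangle}.
\]
The last integration, in $z_j$, uses the first bound in (\ref{w2}). Thus
\begin{equation}\label{multi}
\|\langle\xi,P_1GP_2\cdots GP_n\psi\rangle\|\le nC^n\delta^{-(n-1)/2}\prod_{i=1}^n\|h_i\| .
\end{equation}

By (\ref{psib}) and (\ref{w1}), the first term of (\ref{M11}) is the sum of $\kappa h$, a linear function of $h$ with norm $O(\delta^{1/2})$, and an element of norm $O(\delta)$ that does not depend on $h$. Summing (\ref{multi}) over $n\ge2$, we obtain
\[
M_{11}=\kappa h+\mathcal N(h),\qquad \|\mathcal N(h)\|\le C\delta,\qquad \|\mathcal N(h)-\mathcal N(h')\|\le C\delta^{1/4}\|h-h'\|
\]
for real $h,h'$ in the ball of radius $\delta^{3/4}$. The function $\mathcal N(h)$ is real. For small $\delta$, the map $h\mapsto\delta e-\mathcal N(h)$ is a contraction of this ball. For its fixed point, $M_{11}=\delta e(\varsigma)$ when $|\varsigma|\le1$. So, on this segment, $M_{11}$ vanishes exactly on $\mathcal T'$. Finally, $\|w_h\|_2\le C\delta^{1/4}$, so $\|u\|_2^2<\pi+\varepsilon$ for small $\delta$. This proves Lemma \ref{l7} and Theorem \ref{tS}. \qed

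\end{document}
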